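\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Cov}{Cov}

\title{\bf Explicit $\Lambda(p)$ sets and Euclidean subspaces\\ via high-dimensional expander codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every real $p>2$ and every $\eps>0$ we construct explicit sets
$E\subseteq\{0,\dots,N-1\}$ with $\Omega(N^{2/p-\eps})$ elements such that
$$
\Big\|\sum_{\xi\in E}a_\xi e^{2\pi i\xi x}\Big\|_{L_p[0,1]}
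\le K\Big(\sum_{\xi\in E}|a_\xi|^2\Big)^{1/2},
$$
where $K$ does not depend on $N$. Each element is computed in deterministic time
$(\log N)^{O(1)}$, and the exponent $2/p$ cannot be exceeded. Up to the $\eps$,
this derandomizes Bourgain's solution of the $\Lambda(p)$-set problem. Explicit
sets of this quality were known for even integers $p$; for $2<p<4$ the known
explicit sets had $O(\sqrt N)$ elements.

The construction also works for the Walsh system. It gives explicit Euclidean
subspaces of $\ell_p^N$ of dimension $N^{2/p-\eps}$, and of $\ell_1^N$ of
dimension $N^{1-\eps}$, that are spanned by sign vectors and have constant
distortion. The proof rests on a local-to-global inequality for entropy on a
Tanner code whose checks are the faces of a high-dimensional expander.
\end{abstract}

\section{Introduction}

The space $\ell_p^N$ has subspaces of bounded Euclidean distortion and dimension
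$\Omega(N)$ when $1\le p\le2$ \cite{FLM,Kas}. When $p>2$ the largest such
dimension is of order $N^{2/p}$ \cite{BDGJN,FLM}. These subspaces are found by
random choice, and it is a long-standing problem to write them down
\cite[Sec.~2.2]{JS}.

The oldest explicit examples are spanned by characters. For a set $E$ of
characters of a compact abelian group, let $K_p(E)$ be the least $K$ such that
$$
\|f\|_p\le K\|f\|_2\qquad\text{for every trigonometric polynomial $f$ with spectrum in $E$.}
$$
Here $p>2$, and norms are taken with respect to Haar probability measure. One
calls $E$ a \emph{$\Lambda(p)$ set} if $K_p(E)<\infty$. By H\"older's inequality,
all the norms between $L_1$ and $L_p$ are then equivalent on the span of $E$.

Rudin \cite{Rud} showed that every $E\subseteq\{0,\dots,N-1\}$ satisfies
\begin{equation}\label{eq:rudin}
|E|\lesssim K_p(E)^2N^{2/p}.
\end{equation}
He constructed matching examples for even integers $p$, where $\|f\|_p^p$ counts
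solutions of a linear equation, and he asked whether the classes $\Lambda(p)$ are
distinct for other exponents. Almost thirty years later Bourgain \cite{Bou89}
proved that random sets match \eqref{eq:rudin} for every $p>2$. The later proofs
of this theorem \cite{Tal,BIK} also select the set at random.

\subsection{Previous results and our contributions}

When $p$ is not an even integer, the best explicit sets with bounded $K_p$ that
we know of are Rudin's sets for the next even integer. They have about
$N^{1/\lceil p/2\rceil}$ elements. This is $\sqrt N$ throughout the range
$2<p\le4$, although the truth approaches $N$ as $p\to2$.

Larger explicit sets are available if $K_p$ may grow like $N^{\eps}$. One can
take lattice points on a paraboloid for special values of $p$ \cite{BD}, or
Cantor sets built from a fixed $\Lambda(p)$ set of digits \cite{LW}. Bourgain
\cite{Bou13} observed that restriction estimates give explicit almost Euclidean
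subspaces of $\ell_p^N$ of dimension about $N^{4/p-1}$ for $p=2d/(d-1)$, $d\ge4$.

More is known for subspaces of $\ell_1^N$ that need not be spanned by characters.
Indyk \cite{Ind} obtained distortion $1+o(1)$ in dimension $N^{1-o(1)}$.
Guruswami, Lee and Razborov \cite{GLR} used expander codes to reach dimension
$(1-o(1))N$ with distortion $(\log N)^{O(\log\log\log N)}$. Their argument passes
through about $\log\log N$ scales and loses a factor at each. It is the starting
point of this paper. We give a local-to-global argument that involves no
induction on scales, and so produces a constant.

\begin{theorem}\label{thm:main}
For every $p>2$ and $\eps>0$ there are a constant $K$ and sets
$E_N\subseteq\{0,\dots,N-1\}$ with
$$
|E_N|\gtrsim N^{2/p-\eps}\qquad\text{and}\qquad K_p(E_N)\le K .
$$
Given $N$ and $i$, a deterministic algorithm computes the $i$-th element of a
fixed enumeration of $E_N$ in time $(\log N)^{O(1)}$. When $N$ is a power of $2$,
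the same holds for sets of Walsh characters of $\F_2^{\log_2N}$.
\end{theorem}

In particular, any two of Rudin's classes above $2$ are separated by an explicit
set of nearly maximal density.

\begin{cor}\label{cor:infinite}
Let $2<p<q$ and $0<\eps<2/p-2/q$. There is a $\Lambda(p)$ set $E$ of positive
integers such that $E\cap[N]$ has $\Omega(N^{2/p-\eps})$ elements and can be
listed in time $N^{O(1)}$. This set is not $\Lambda(q)$.
\end{cor}

We also get an explicit form of Dvoretzky's theorem for $\ell_p^N$. In the next
statement $\|y\|_q=(\frac1N\sum_i|y_i|^q)^{1/q}$ for $y\in\R^N$, and $|x|$ is the
Euclidean length of $x$.

\begin{theorem}\label{thm:sections}
Fix $p>2$ and $\eps,\delta>0$. Each of the following matrices, with $n$ columns
and $O(n^{p/2+\eps})$ rows, can be constructed in deterministic time $n^{O(1)}$.
\begin{enumerate}
\item[(a)] A sign matrix $W$ such that $|x|\lesssim\|Wx\|_1\le\|Wx\|_p\lesssim|x|$
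for all $x\in\R^n$.
\item[(b)] A matrix $W'$ such that
$(1-\delta)c_q|x|\le\|W'x\|_q\le(1+\delta)c_q|x|$ for all $x\in\R^n$ and all
$1\le q\le p$, where the numbers $c_q>0$ do not depend on $x$.
\end{enumerate}
\end{theorem}

Any such matrix needs $\Omega(n^{p/2})$ rows \cite{BDGJN}. Taking $p$ close to
$2$ in (a) gives sections of $\ell_1^N$ with constant distortion and dimension
$N^{1-\eps}$, spanned by Walsh functions. For Walsh functions a loss of this kind
in the exponent is unavoidable. We do not remove the $\eps$ from
Theorem~\ref{thm:main}, and we do not obtain constant distortion in $\ell_1^N$ at
proportional dimension; see Section~\ref{sec:discussion}.

\subsection{Proof techniques}

\subsubsection{Entropy in place of spreading}

We measure the concentration of $f$ by the entropy of the probability density
$\mu=|f|^p/\|f\|_p^p$. Suppose that $f$ is a function of many variables. For a set
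$S$ of variables, let $h(S)$ be the amount of entropy that $\mu$ lacks on $S$ once
the other variables are fixed. A $\Lambda(p')$ inequality in the variables $S$,
for some $p'>p$, bounds $h(S)$ by a constant. The function $h$ is monotone and
submodular, so it can be handled like the rank function of a matroid.

\subsubsection{The main construction}

Start with a small $\Lambda(p')$ set $B$, found by exhaustive search. A Cartesian
power $B^V$ has the right size, but product functions show that its constant is
exponential in $|V|$. We prove that the constant becomes bounded when $B^V$ is
intersected with any coset of a suitable linear code of rate close to $1$.

The factors are indexed by the vertices of a high-dimensional expander, and each
face with $k$ vertices carries parity checks. We compare two estimates for the
union $J$ of $s^2$ random bundles of variables inside one top face. The checks
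force the variables of $s$ random vertices to account for nearly all of $h(J)$,
so $\Ex h(J)=O(s)$. On the other hand, expansion and the distance of the code
show that a nonzero codeword vanishes on $J$ with probability $e^{-\Omega(s^2)}$.
For a large constant $s$, the two estimates together force $\int\sqrt\mu$ to be
bounded below. This is the desired $\Lambda(p)$ inequality.

\subsubsection{Putting it together}

We keep all of $B^V$, and append to each word a short tag that records its coset.
The tags come from a classical $\Lambda(\kappa)$ set with $\kappa$ even. This
turns a construction for messages of length $O(\log n)$ into one for messages of
length $n$. After three rounds, the exhaustive search at the bottom takes
negligible time.

\subsubsection{Connections to discrete codes}

Imposing local constraints along an expander is the method of Tanner \cite{Tan}
and Sipser and Spielman \cite{SS}, which \cite{GLR} carried over to Euclidean
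sections. Finding the inner object by search goes back to Forney \cite{For}. When
$\mu$ is uniform on a subgroup, Theorem~\ref{thm:boost} says that a subcode with
bounded projection at every vertex has bounded size. This is a form of list
recovery at high rate, a property studied for expander codes by Hemenway and
Wootters \cite{HW}. What we need is its extension to arbitrary densities.
High-dimensional expanders were used as samplers in \cite{DK,DHKNT}. The
chain-rule step in our proof is related to the conditioning argument of
Raghavendra and Tan \cite{RT}.

\subsection{Organization}

Section~\ref{sec:prelim} collects facts about expanders, $\Lambda(p)$ constants
and entropy. Section~\ref{sec:seed} supplies the initial sets.
Section~\ref{sec:boost} proves the local-to-global inequality and deduces the
results above. Section~\ref{sec:discussion} describes what remains open.

\subsection{Relationship to limited independence}

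For even $p$, one can generate $n$ signs that are $p$-wise independent from
$\frac p2\log_2n+O(1)$ random bits \cite{ABI}. Such signs satisfy Khintchine's
inequality for the $p$-th moment. A random row of the matrix $W$ in
Theorem~\ref{thm:sections} satisfies that inequality for any real $p>2$, and it
uses $(\frac p2+\eps)\log_2n+O(1)$ bits. For the lower bound
$\Ex|\sum_i\pm x_i|\gtrsim|x|$, usually derived from $4$-wise independence,
$(1+\eps)\log_2n+O(1)$ bits suffice. Each sign is computed from the seed in time
$(\log n)^{O(1)}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We put $[n]=\{1,\dots,n\}$. Constants implied by $\lesssim$, $O(\cdot)$ and
similar symbols may depend on fixed parameters such as $p,\eps,\delta$, but not on
$n$ or $N$. Logarithms without a base are natural. Every discrete group below is
isomorphic to some $\Z^m$ or $\F_2^m$. Its element $\xi$ defines a character
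$\chi_\xi$ of the compact dual group. The \emph{spectrum} of a function is the
support of its Fourier transform.

\subsection{High-dimensional expanders}

Let $X$ be an $R$-uniform hypergraph on a vertex set $V$, with no isolated
vertices. Suppose that $\tau\subseteq V$ lies in an edge and $|\tau|\le R-2$; the
empty set is allowed. Choose a uniformly random edge $A\supseteq\tau$, and then a
uniformly random ordered pair of distinct vertices of $A\setminus\tau$. This pair
is one step of a stationary reversible Markov chain, the \emph{link walk} of
$\tau$.

\begin{defn}
The hypergraph $X$ is a \emph{$\lambda$-expander} if the second largest eigenvalue
of every link walk is at most $\lambda$.
\end{defn}

\begin{theorem}[Kaufman and Oppenheim \cite{KO}]\label{thm:hdx}
For every $R\ge3$ and $\lambda>0$ there is a constant $D$ with the following
property. Given $M$, one can construct in deterministic time $M^{O(1)}$ an
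$R$-uniform $\lambda$-expander that has between $M$ and $DM$ edges, and in which
each vertex lies in at most $D$ edges.
\end{theorem}

These hypergraphs are coset complexes of $\mathrm{SL}_R(\F[z]/(z^j))$ for a fixed
large finite field $\F$. Their edges correspond to the group elements, so the
number of edges grows by a constant factor when $j$ increases by $1$. The first
bounded-degree examples were the Ramanujan complexes; see \cite{LSV,DK}.

We use expansion only through the next lemma. It is a weak form of known bounds
for swap walks \cite{AJT,DD}, and we include the short proof.

\begin{lemma}\label{lem:mixing}
Let $X$ be an $R$-uniform $\lambda$-expander with $R\ge r+1/\lambda$. Let
$(x_1,\dots,x_R)$ be a uniformly random edge in uniformly random order. If
$I,I'\subseteq[r]$ are disjoint, and $F,F'$ are $[0,1]$-valued functions of
$(x_i)_{i\in I}$ and $(x_i)_{i\in I'}$ respectively, then
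$$
|\Cov(F,F')|\le\lambda|I||I'| .
$$
\end{lemma}

\begin{proof}
We may assume that $I$ and $I'$ are nonempty. We prove the bound conditionally on
the values of $(x_i)_{i\in L}$, for every $L\subseteq[r]\setminus(I\cup I')$, by
induction on $|I|+|I'|$.

Suppose that $|I|=|I'|=1$. The two vertices form a step of a link walk. Let $g$ be
an eigenfunction of that walk with mean $0$, variance $1$ and eigenvalue $\theta$.
The $R'=R-|L|$ unconditioned vertices are exchangeable, so
$$
0\le\Ex\Big(\sum_{i\notin L}g(x_i)\Big)^2=R'\big(1+(R'-1)\theta\big).
$$
Hence $\theta\ge-1/(R'-1)\ge-\lambda$. All nontrivial eigenvalues therefore lie in
$[-\lambda,\lambda]$, which gives the claim.

Otherwise we may assume that $|I|\ge2$. For $i\in I$,
$$
\Cov(F,F')=\Ex\,\Cov(F,F'\mid x_i)+\Cov\big(\Ex[F\mid x_i],F'\big).
$$
By induction the two terms are at most $\lambda(|I|-1)|I'|$ and $\lambda|I'|$ in
absolute value.
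\end{proof}

\subsection{Operations on $\Lambda(p)$ sets}

The following facts are standard. Part (c) is a simple variant of a transference
theorem of Meyer \cite{Mey}.

\begin{lemma}\label{lem:ops}
Let $p>2$. All sets below are finite.
\begin{enumerate}
\item[(a)] If a homomorphism $\pi:\Gamma\to\Gamma'$ is injective on $E$, then
$K_p(E)\le K_p(\pi E)$.
\item[(b)] Let $E\subseteq\Gamma\times\Gamma'$ have projection $E'\subseteq\Gamma'$
and fibers $E_\eta=\{\xi:(\xi,\eta)\in E\}$. Then
$K_p(E)\le K_p(E')\max_{\eta\in E'}K_p(E_\eta)$.
\item[(c)] Let $E\subseteq\prod_{i=1}^m\{0,\dots,2^{a_i}-1\}\subseteq\Z^m$. Write
the $i$-th coordinate of each element with $a_i+\lceil\log_2m\rceil$ binary
digits, and concatenate these strings. The resulting set $E^*$ of integers
satisfies $K_p(E^*)\le e^{2\pi}K_p(E)$.
\item[(d)] Let $\kappa\ge p$ be an even integer, and let $\mathcal R$ be $\Z$ or a
finite field of characteristic $2$. Every set of vectors of the form
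$(1,\sigma,\dots,\sigma^{\kappa-1})\in\mathcal R^\kappa$ has $K_p\le\sqrt\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $f=\sum_{\xi\in E}c_\xi\chi_\xi$, and let $\pi^*$ be the dual homomorphism.
Then $f(x+\pi^*y)=\sum_\xi c_\xi\chi_\xi(x)\chi_{\pi\xi}(y)$. Apply the inequality
for $\pi E$ in the variable $y$, and integrate its $p$-th power over $x$.

(b) Write $f(x,y)=\sum_{\eta\in E'}f_\eta(x)\chi_\eta(y)$. The inequality for $E'$
and the triangle inequality in $L_{p/2}$ give
$$
\|f\|_p^2\le K_p(E')^2\Big\|\sum_\eta|f_\eta|^2\Big\|_{p/2}
\le K_p(E')^2\sum_\eta K_p(E_\eta)^2\|f_\eta\|_2^2 .
$$

(c) Put $Q_i=2^{a_i+\lceil\log_2m\rceil}$ and $P_i=Q_1\cdots Q_{i-1}$, so that
$\xi$ is sent to $\sum_iP_i\xi_i$. A polynomial with spectrum in $E^*$ has the form
$f^*(x)=f(P_1x,\dots,P_mx)$, where $f$ has spectrum in $E$ and the same
coefficients. If $x$ is uniform in $[0,1)$, its mixed-radix digits
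$z_i=\lfloor Q_i\{P_ix\}\rfloor$ are independent and uniform. Put
$y_i=(z_i+u_i)/Q_i$, with new independent variables $u_i$ uniform in $[0,1)$. Then
$y$ is uniform on the $m$-torus, and $|\{P_ix\}-y_i|\le1/Q_i$. Expanding $f$ in
its Taylor series at $y$ gives
$$
\|f^*\|_p\le\sum_{\nu_1,\dots,\nu_m\ge0}\|\partial^\nu f\|_p
\prod_i\frac{Q_i^{-\nu_i}}{\nu_i!}.
$$
Each derivative has spectrum in $E$, so
$\|\partial^\nu f\|_p\le K_p(E)\|f\|_2\prod_i(2\pi2^{a_i})^{\nu_i}$. Since
$\sum_i2^{a_i}/Q_i\le1$, the series is at most $e^{2\pi}K_p(E)\|f\|_2$.

(d) By the Vandermonde determinant, any $\kappa$ or fewer of these vectors are
linearly independent. The corresponding characters are thus $\kappa$-wise
independent symmetric random variables of modulus $1$. The $\kappa$-th absolute
moment of a linear combination is the same as under full independence, and
Khintchine's inequality applies.
\end{proof}

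\subsection{$\Lambda(p)$ constants and entropy}

Let $G$ be the dual of $\Gamma$, let $\cI$ be a finite set, and let $\mu$ be a
continuous probability density on $G^\cI$. Put $\Ent(\mu)=\int\mu\log\mu$. For
$S\subseteq\cI$, let $M_S$ be the operator that averages over the variables in
$S$. It is the Fourier projection onto $\{\xi\in\Gamma^\cI:\xi_S=0\}$, where
$\xi_S$ denotes the restriction of $\xi$ to $S$.

\begin{defn}
The \emph{deficiency} of $\mu$ on $S$ is $h(S)=\Ent(\mu)-\Ent(M_S\mu)$. We write
$h(S\mid T)=h(S\cup T)-h(T)$.
\end{defn}

For $y\in G^{\cI\setminus S}$ with $M_S\mu(y)>0$, let
$\mu_y=\mu(\cdot,y)/M_S\mu(y)$ be the conditional density on $G^S$. Then
\begin{equation}\label{eq:fibers}
h(S)=\int M_S\mu(y)\,\Ent(\mu_y)\,dy .
\end{equation}

\begin{lemma}\label{lem:entropy}
The deficiency has the following properties.
\begin{enumerate}
\item[(a)] It is increasing and submodular, and $h(\emptyset)=0$. In particular
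$h(S\mid T)$ is subadditive in $S$ and decreasing in $T$.
\item[(b)] $\|M_S\sqrt\mu\|_2^2\ge e^{-h(S)}$.
\item[(c)] Let $2<p<p'$, and let $\mu=|f|^p/\|f\|_p^p$ for a nonzero polynomial
$f$. Suppose that $\xi_S\in B$ for every $\xi$ in the spectrum of $f$, where
$K_{p'}(B)\le K$. Then $h(S)\le\frac{pp'}{p'-p}\log K$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Monotonicity is Jensen's inequality. The number $-\Ent(M_S\mu)$ is the Shannon
entropy, relative to Haar measure, of the marginal of $\mu$ on $\cI\setminus S$.
Entropy is submodular in the set of variables, and taking complements preserves
submodularity.

(b) Jensen's inequality for the measure $\mu_y$ gives
$\int\sqrt{\mu_y}\ge e^{-\Ent(\mu_y)/2}$. A second application, together with
\eqref{eq:fibers}, gives
$$
\|M_S\sqrt\mu\|_2^2=\int M_S\mu(y)\Big(\int\sqrt{\mu_y}\Big)^2dy
\ge\int M_S\mu(y)\,e^{-\Ent(\mu_y)}\,dy\ge e^{-h(S)} .
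$$

(c) The function $g=f(\cdot,y)$ has spectrum in $B$, so
$\|g\|_{p'}\le K\|g\|_2\le K\|g\|_p$. Also $\mu_y=|g|^p/\|g\|_p^p$. With
$\theta=p'/p$, Jensen's inequality gives
$$
\Ent(\mu_y)\le\frac1{\theta-1}\log\int\mu_y^\theta
=\frac{p'}{\theta-1}\log\frac{\|g\|_{p'}}{\|g\|_p}\le\frac{pp'}{p'-p}\log K .
$$
Now use \eqref{eq:fibers}.
\end{proof}

\section{A slow construction of optimal size}\label{sec:seed}

We treat the two cases of Theorem~\ref{thm:main} together. In the \emph{integer
case} a binary string stands for the integer that it represents. In the
\emph{Walsh case} it stands for a vector over $\F_2$. Adding leading zeros does
not affect $K_p$ in either case.

\begin{defn}
A \emph{$(p,\alpha)$-encoder} is a family of injective maps
$\omega_n:\{0,1\}^n\to\{0,1\}^{\lceil\alpha n\rceil}$, defined for all
sufficiently large $n$, whose images have uniformly bounded $K_p$.
\end{defn}

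Injectivity forces $\alpha\ge1$. Our aim is a polynomial-time encoder with
$\alpha$ close to $p/2$. We begin with a very slow one.

\begin{theorem}[Bourgain \cite{Bou89}]\label{thm:bourgain}
For each $p>2$ there is a constant $C(p)$ such that every set of $M$ characters of
a compact abelian group has a subset $E$ with $|E|\ge M^{2/p}$ and
$K_p(E)\le C(p)$.
\end{theorem}

\begin{prop}\label{prop:seed}
For each rational $p>2$ there is a $(p,p/2)$-encoder computable in time
$2^{2^{O(n)}}$.
\end{prop}

\begin{proof}
There are $M=2^{\lceil pn/2\rceil}$ strings of the output length. By
Theorem~\ref{thm:bourgain}, some $2^n$ of them form a set with $K_p\le C(p)$.

For any set $E$ of these strings, $K_p(E)$ can be computed to within $1$ in time
$M^{O(M)}$. Indeed, $\|f\|_p$ is a $\sqrt M$-Lipschitz function of the coefficient
vector, so it suffices to examine a net of $M^{O(M)}$ unit vectors. In the Walsh
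case each norm is a finite sum. In the integer case $|f|$ is
$2\pi M^{3/2}$-Lipschitz on the circle, so a Riemann sum with $M^{O(1)}$ points is
accurate enough.

Among all sets of $2^n$ strings, take the first one with the smallest computed
value, and let $\omega_n$ list it in order. Its constant is at most $C(p)+2$.
\end{proof}

\section{Boosting via high-dimensional expanders}\label{sec:boost}

\subsection{The Tanner construction}

Let $X$ be an $R$-uniform hypergraph on $V$, and let $2\le k\le R$. Our code has
the set of \emph{positions}
$$
\cI=\{(A,\tau,v):\ A\in X,\ \ \tau\subseteq A,\ \ |\tau|=k,\ \ v\in\tau\}.
$$
Put $m=|\cI|=k\binom Rk|X|$. Let $C_v$ be the set of positions with last entry $v$.
The sets $C_v$ partition $\cI$. Each pair $(A,\tau)$ defines a \emph{local check},
the homomorphism
$$
\Gamma^\cI\to\Gamma,\qquad\xi\mapsto\sum_{v\in\tau}\xi_{(A,\tau,v)} .
$$
Each position occurs in exactly one local check. Hence there are only $m/k$ local
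checks, however large $R$ and the degrees of $X$ may be.

\begin{defn}
An \emph{$(X,k)$-code} is a subgroup $\cC\le\Gamma^\cI$ on which all local checks
vanish, and in which every nonzero element has at least $m/k$ nonzero coordinates.
\end{defn}

We write $\cC^\perp\le G^\cI$ for the annihilator of $\cC$. A function that is
invariant under translation by $\cC^\perp$ has spectrum in $\cC$.

\subsection{The entropy-boosting theorem}

Given an integer $k\ge2$ and a real number $t\ge1$, define
\begin{equation}\label{eq:parameters}
s=\lceil2k^2t\rceil,\quad H=kts,\quad r=s+ks^2,\quad
\lambda=\frac{e^{-H}}{4r^2},\quad R=\lceil r+1/\lambda\rceil .
\end{equation}

\begin{theorem}\label{thm:boost}
With the parameters \eqref{eq:parameters}, let $X$ be an $R$-uniform
$\lambda$-expander and let $\cC$ be an $(X,k)$-code. Let $\mu$ be a continuous
$\cC^\perp$-invariant probability density on $G^\cI$ such that $h(C_v)\le t$ for
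every $v\in V$. Then
$$
\Big(\int\sqrt\mu\Big)^2\ge\tfrac12e^{-H}.
$$
\end{theorem}

\begin{proof}
Suppose that $w$ is a set of $k-1$ vertices, that $v\notin w$, and that
$w\cup\{v\}$ lies in an edge. Define the \emph{bundle}
$$
e(v,w)=\big\{(A,\,w\cup\{v\},\,v):\ A\in X,\ A\supseteq w\cup\{v\}\big\}
\subseteq C_v ,
$$
and put $C_w=\bigcup_{u\in w}C_u$. Because of the local checks, a codeword that
vanishes on $C_w$ also vanishes on $e(v,w)$. The spectrum of $\mu$ lies in $\cC$.
So if $S$ is any union of bundles with the same $w$, then
$M_{C_w\cup S}\,\mu=M_{C_w}\mu$, and therefore
\begin{equation}\label{eq:star}
h(S)\le h(C_w\cup S)=h(C_w)\le(k-1)t .
\end{equation}

Choose a uniformly random edge of $X$ in uniformly random order. Call its first
$s$ vertices $u_1,\dots,u_s$. Divide the next $ks^2$ vertices into $s^2$
consecutive groups of size $k$. Let $v_j$ be the first vertex of the $j$-th group,
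and let $w_j$ be the set of its other vertices. Put
$$
U=\bigcup_{i=1}^sC_{u_i},\qquad J=\bigcup_{j=1}^{s^2}e(v_j,w_j).
$$

\medskip\noindent\emph{Step 1: $J$ has small deficiency.}
Fix $j$. Let $e_i=e(u_i,w_j)$ for $i\le s$, and let $e_{s+1}=e(v_j,w_j)$. These
bundles are defined because all the vertices involved lie in one edge. The
sequence $e_1,\dots,e_{s+1}$ is exchangeable. Hence, for every $i\le s+1$,
$$
\Ex\,h(e_i\mid e_1\cup\dots\cup e_{i-1})
=\Ex\,h(e_{s+1}\mid e_1\cup\dots\cup e_{i-1})\ge\Ex\,h(e_{s+1}\mid U).
$$
The inequality uses Lemma~\ref{lem:entropy}(a) and the inclusion
$e_1\cup\dots\cup e_s\subseteq U$. Summed over $i$, the left side equals
$\Ex\,h(e_1\cup\dots\cup e_{s+1})$, which is at most $(k-1)t$ by \eqref{eq:star}.
Thus
$$
\Ex\,h\big(e(v_j,w_j)\mid U\big)\le\frac{(k-1)t}{s+1}.
$$
By monotonicity and subadditivity,
\begin{equation}\label{eq:upper}
\Ex\,h(J)\le\Ex\,h(U)+\sum_{j=1}^{s^2}\Ex\,h\big(e(v_j,w_j)\mid U\big)
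\le st+(k-1)ts=H .
\end{equation}

\medskip\noindent\emph{Step 2: a nonzero codeword rarely vanishes on $J$.}
Fix $0\ne\xi\in\cC$. Let $F_j$ be the indicator of the event that $\xi$ vanishes on
$e(v_j,w_j)$. A bundle includes positions from all edges through its face, so
$F_j$ is a function of the $j$-th group of $k$ vertices alone.

If $A$ is the chosen edge, then $(A,w_j\cup\{v_j\},v_j)$ is a uniformly random
position, and it belongs to $e(v_j,w_j)$. Hence $\Ex F_j\le1-1/k$. By
Lemma~\ref{lem:mixing},
$$
\Ex[F_1\cdots F_j]\le(1-1/k)\,\Ex[F_1\cdots F_{j-1}]+\lambda k^2(j-1).
$$
We iterate this and use $s^2/k\ge2H$ and $e^H\ge4$. The result is
\begin{equation}\label{eq:hit}
\Pr[\xi_J=0]\le e^{-s^2/k}+\lambda k^2s^4\le e^{-2H}+\tfrac14e^{-H}
\le\tfrac12e^{-H}.
\end{equation}

\medskip\noindent\emph{Step 3: comparison.}
The function $\varphi=\sqrt\mu$ has $\|\varphi\|_2=1$. It is
$\cC^\perp$-invariant, so its spectrum lies in $\cC$. By
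Lemma~\ref{lem:entropy}(b), convexity and \eqref{eq:upper},
$$
\Ex\|M_J\varphi\|_2^2\ge\Ex\,e^{-h(J)}\ge e^{-H}.
$$
By Parseval's identity and \eqref{eq:hit},
$$
\Ex\|M_J\varphi\|_2^2=\sum_{\xi\in\cC}|\widehat\varphi(\xi)|^2\Pr[\xi_J=0]
\le\Big(\int\varphi\Big)^2+\tfrac12e^{-H}.
$$
The theorem follows from these two bounds.
\end{proof}

\begin{cor}\label{cor:boost}
Let $2<p<p'$, $K\ge1$ and $k\ge2$. Put
$t=\max\{1,\frac{pp'}{p'-p}\log K\}$, and let $H$, $X$ and $\cC$ be as in
Theorem~\ref{thm:boost}. Suppose that a finite set $T\subseteq\Gamma^\cI$ lies in a
coset of $\cC$, and that its projection to $\Gamma^{C_v}$ has $K_{p'}\le K$ for
every $v$. Then $K_p(T)\le2e^H$.
\end{cor}

\begin{proof}
Let $f\ne0$ have spectrum in $T\subseteq\xi_0+\cC$. For $z\in\cC^\perp$ we have
$f(x+z)=\chi_{\xi_0}(z)f(x)$, so $\mu=|f|^p/\|f\|_p^p$ is $\cC^\perp$-invariant.
Lemma~\ref{lem:entropy}(c) gives $h(C_v)\le t$ for every $v$.
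Theorem~\ref{thm:boost} and H\"older's inequality now give
$$
\|f\|_p\le(2e^H)^{1/p}\|f\|_{p/2}
\le(2e^H)^{1/p}\,\|f\|_1^{\frac1{p-1}}\,\|f\|_p^{\frac{p-2}{p-1}} .
$$
Hence $\|f\|_p\le2e^H\|f\|_1\le2e^H\|f\|_2$.
\end{proof}

\subsection{Putting things together}

\subsubsection{First step: one round of concatenation}

\begin{prop}\label{prop:round}
Let $2<p<p'$, and let $\alpha'<\alpha$ be rational. From any
$(p',\alpha')$-encoder $\omega'$ one obtains a $(p,\alpha)$-encoder $\omega$ such
that $\omega_n$ is computed in time $n^{O(1)}$, apart from at most $n$ evaluations
of $\omega'$ on inputs of length $\Theta(\log n)$.
\end{prop}

\begin{proof}
\emph{Parameters.} Let $K$ bound $K_{p'}$ for all the images of $\omega'$. Fix an
even integer $\kappa\ge p$, and an integer $k\ge3$ with
\begin{equation}\label{eq:rate}
\alpha'\Big(1+\frac{4\kappa^2}k\Big)+\frac1k<\alpha .
\end{equation}
Define $t$ as in Corollary~\ref{cor:boost}, and $H,\lambda,R$ by
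\eqref{eq:parameters}. Since $K$ is valid for all input lengths, these constants
are fixed before the hypergraph is chosen.

Let $n$ be large. By Theorem~\ref{thm:hdx} we can construct an $R$-uniform
$\lambda$-expander $X$ of bounded degree whose number of positions satisfies
$$
m=\Theta(n/\log n),\qquad m\le\frac n{k\log_2n}.
$$
Then $1\le|C_v|=O(1)$ for every $v$. Put $b=\lceil n/m\rceil$ and
$a=\lceil\alpha'b\rceil$. We have
$$
b=\Theta(\log n),\qquad2^a\ge n^3\ge2m^2,\qquad am=(\alpha'+o(1))n .
$$
Let $\Gamma=\Z$ in the integer case and $\Gamma=\F_{2^a}$ in the Walsh case. In
both cases an $a$-bit string is an element of $\Gamma$.

\medskip\noindent\emph{The inner encoding.}
Pad the input to $bm$ bits, and assign $b|C_v|$ of them to each vertex $v$. Apply
$\omega'$ to these bits. Pad the result with leading zeros to length $a|C_v|$, and
cut it into $|C_v|$ strings of $a$ bits, one for each position in $C_v$. This
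produces a word $\xi\in\Gamma^\cI$, which determines the input.

Let $B_v\subseteq\Gamma^{C_v}$ be the set of possible values of $\xi_{C_v}$. Then
$K_{p'}(B_v)\le K$. This is immediate in the Walsh case. In the integer case it
follows from Lemma~\ref{lem:ops}(a), applied to the homomorphism that reassembles
an integer from its digits in base $2^a$.

\medskip\noindent\emph{The checks.}
Number the positions $1,\dots,m$. To the $m/k$ local checks add the $m/k$ global
checks
$$
\xi\mapsto\sum_{i=1}^m\theta_{ij}\xi_i\qquad(0\le j<m/k).
$$
In the Walsh case take $\theta_{ij}=\theta_i^j$, where $\theta_1,\dots,\theta_m$
are distinct nonzero field elements. In the integer case choose a prime
$P\in(m,2m]$, and let $\theta_{ij}\in\{0,\dots,P-1\}$ be the residue of $i^j$
modulo $P$; the sum itself is taken in $\Z$.

Any $m/k$ positions give a square matrix with nonzero determinant, since it is a
Vandermonde matrix over $\F_{2^a}$ or modulo $P$. So the common kernel $\cC$ of all
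$2m/k$ checks is an $(X,k)$-code.

The value of each check on our word $\xi$ fits in $2a$ bits, because in the integer
case it lies in $[0,2m^22^a)$. Concatenate these values into a string $\sigma$ of
length $\ell=4am/k$. Words with the same $\sigma$ lie in one coset of $\cC$.

\medskip\noindent\emph{The output.}
Read $\sigma$ as an integer or as an element of $\F_{2^\ell}$, according to the
case, and form
$$
\big(\xi;\ 1,\sigma,\sigma^2,\dots,\sigma^{\kappa-1}\big).
$$
Let $E$ be the set of all vectors obtained in this way. Its projection to the last
$\kappa$ coordinates has $K_p\le\sqrt\kappa$, by Lemma~\ref{lem:ops}(d). Each fiber
lies in a coset of $\cC$ and in $\prod_vB_v$, so it has $K_p\le2e^H$ by
Corollary~\ref{cor:boost}. Lemma~\ref{lem:ops}(b) gives
$K_p(E)\le2\sqrt\kappa\,e^H$.

Write each coordinate of $\xi$ with $a$ bits and each power of $\sigma$ with
$\kappa\ell$ bits, and output the concatenation. In the integer case, first add
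$\lceil\log_2(m+\kappa)\rceil$ leading zeros to each coordinate. By
Lemma~\ref{lem:ops}(c), the set of outputs has
$K_p\le2e^{2\pi}\sqrt\kappa\,e^H$. This bound does not depend on $n$.

The length of the output is at most
$$
am+\kappa^2\ell+(m+\kappa)\lceil\log_2(m+\kappa)\rceil
\le\Big(\alpha'\Big(1+\frac{4\kappa^2}k\Big)+\frac1k+o(1)\Big)n .
$$
By \eqref{eq:rate} this is less than $\alpha n$ for large $n$, and we pad the output
to length $\lceil\alpha n\rceil$. We used $|V|\le n$ evaluations of $\omega'$. All
other steps take time $n^{O(1)}$, including the construction of the fields of
characteristic $2$ \cite{Sho}.
\end{proof}

\subsubsection{Second step: three rounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose rational numbers
$$
p<p_3<p_2<p_1<p_0,\qquad p_0/2=\alpha_0<\alpha_1<\alpha_2<\alpha_3
$$
with $1/\alpha_3>2/p-\eps$. Proposition~\ref{prop:seed} gives a
$(p_0,\alpha_0)$-encoder with running time $2^{2^{O(n)}}$. Three applications of
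Proposition~\ref{prop:round} give $(p_i,\alpha_i)$-encoders for $i=1,2,3$. Their
running times are, in turn,
$$
2^{n^{O(1)}},\qquad2^{(\log n)^{O(1)}},\qquad
n^{O(1)}2^{(\log\log n)^{O(1)}}=n^{O(1)} .
$$
Given a large $N$, take the largest $n$ with $2^{\lceil\alpha_3n\rceil}\le N$. Let
$E_N$ be the image of $\{0,1\}^n$ under the last encoder. Then
$|E_N|=2^n\gtrsim N^{1/\alpha_3}$, and $K_p(E_N)\le K_{p_3}(E_N)=O(1)$. For the
finitely many remaining $N$, take $E_N=\{0\}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
Let $E=\bigcup_{j\ge0}(2^j+E_{2^j})$. Its size and the time needed to list it are
as stated. Let $f$ have spectrum in $E$, and let $f_j$ be the part of $f$ with
frequencies in $[2^j,2^{j+1})$. The Littlewood--Paley inequality gives
$$
\|f\|_p^2\lesssim\Big\|\sum_j|f_j|^2\Big\|_{p/2}\le\sum_j\|f_j\|_p^2
\le K^2\|f\|_2^2 .
$$
So $E$ is $\Lambda(p)$. Since $2/p-\eps>2/q$, the bound \eqref{eq:rudin} shows that
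$E$ is not $\Lambda(q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sections}]
(a) Apply the Walsh case of Theorem~\ref{thm:main} with a sufficiently small loss
in the exponent. For some power of four $N=O(n^{p/2+\eps})$, it provides $n$ Walsh
functions on $N$ points with $K_p\le K$. Take these as the columns of $W$. Then
$\|Wx\|_2=|x|$ and $\|Wx\|_p\le K|x|$. H\"older's inequality gives
$\|Wx\|_1\ge K^{-p/(p-2)}|x|$.

(b) We may assume that $\delta<1$. Let $\mathcal A$ be the averaging operator of an
explicit $d$-regular multigraph on the rows of $W$, whose nontrivial eigenvalues
are at most $\eta$ in absolute value. Powers of the graphs of \cite{GG} achieve
any fixed $\eta>0$ with constant $d$. The operator $\mathcal A-\Ex$ has norm at
most $\eta$ on $L_2$, and at most $2$ on $L_1$ and $L_\infty$. By the Riesz--Thorin
theorem we can fix $\eta$ so that its norm on $L_{p/2}$ is at most
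$(\delta/3K)^2$.

Let $|x|=1$, $f=Wx$ and $g=(\mathcal Af^2)^{1/2}$. Since $|g-1|^2\le|g^2-1|$, for
every $1\le q\le p$ we have
$$
\|g-1\|_q\le\|g-1\|_p\le\|\mathcal Af^2-1\|_{p/2}^{1/2}\le\delta/3 .
$$

Next, approximate the uniform measure on the unit sphere of $\R^d$ by a finite
multiset $Z\subseteq\mathbb Q^d$. By compactness we can arrange that, for all
$y\in\R^d$ and $1\le q\le p$,
$$
\big(\Ex_{z\in Z}|\langle z,y\rangle|^q\big)^{1/q}
=(1\pm\delta/3)\,c_q\Big(\frac1d\sum_iy_i^2\Big)^{1/2},
$$
where $c_q$ depends only on $q$ and $d$. The multiset $Z$ does not depend on $n$.

Index the rows of $W'$ by pairs $(u,z)$, where $u$ is a row of $W$ and $z\in Z$.
Put $(W'x)_{u,z}=\sum_{i=1}^dz_i(Wx)_{u_i}$, where $u_1,\dots,u_d$ are the
neighbors of $u$. Then $W'$ has $O(N)$ rows, and for $|x|=1$,
$$
\|W'x\|_q=(1\pm\delta/3)\,c_q\|g\|_q=(1\pm\delta)\,c_q . \qedhere
$$
\end{proof}

\section{Discussion}\label{sec:discussion}

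Three limitations of the result deserve mention.

\begin{enumerate}
\item \textbf{The exact exponent.} Bourgain's random sets have $N^{2/p}$ elements,
and ours have $N^{2/p-\eps}$. We pay for the checks, and for the passage from $p'$
to $p$ in Lemma~\ref{lem:entropy}(c). Our bound on $K$ tends to infinity as
$\eps\to0$. An explicit construction of size $\Omega(N^{2/p})$ for exponents other
than the even integers remains open.

\item \textbf{Proportional dimension in $\ell_1^N$.} The problem behind \cite{GLR}
asks for constant distortion in dimension $\Omega(N)$. We do not solve it, and
Walsh functions cannot. If $E$ contains an affine subspace of dimension $j$, the
sum of the characters in that subspace has $\|f\|_2=2^{j/2}\|f\|_1$. By the cube
lemma, every set of more than $C_jN^{1-2^{1-j}}$ Walsh characters contains such a
subspace. Bounded distortion therefore forces $|E|\lesssim N^{1-c}$ for some
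$c>0$. Theorem~\ref{thm:sections}(a) reaches every exponent that this obstruction
allows. For the corresponding obstruction in $\Z$, see \cite{FP}.

\item \textbf{The initial sets.} Our algorithm is deterministic, but its analysis
uses Bourgain's theorem for sets of size $(\log\log\log N)^{O(1)}$. It is
therefore not a new proof that large $\Lambda(p)$ sets exist. An algebraic
replacement for Proposition~\ref{prop:seed} would remove the last search from the
construction.
\end{enumerate}

\begin{thebibliography}{99}
\small

\bibitem{AJT} V.~L. Alev, F.~G. Jeronimo and M.~Tulsiani. Approximating constraint
satisfaction problems on high-dimensional expanders. In \emph{Proc. FOCS}, 2019.

\bibitem{ABI} N.~Alon, L.~Babai and A.~Itai. A fast and simple randomized parallel
algorithm for the maximal independent set problem. \emph{J. Algorithms} 7, 1986.

\bibitem{BDGJN} G.~Bennett, L.~E. Dor, V.~Goodman, W.~B. Johnson and C.~M. Newman.
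On uncomplemented subspaces of $L_p$, $1<p<2$. \emph{Israel J. Math.} 26, 1977.

\bibitem{Bou89} J.~Bourgain. Bounded orthogonal systems and the $\Lambda(p)$-set
problem. \emph{Acta Math.} 162, 1989.

\bibitem{Bou13} J.~Bourgain. Moment inequalities for trigonometric polynomials with
spectrum in curved hypersurfaces. \emph{Israel J. Math.} 193, 2013.
arXiv:1107.1129.

\bibitem{BD} J.~Bourgain and C.~Demeter. The proof of the $l^2$ decoupling
conjecture. \emph{Ann. of Math.} 182, 2015.

\bibitem{BIK} W.~Burstein, A.~Iosevich and B.~Krause. Bourgain's $\Lambda(p)$
selection theorem: a greedy proof with polynomial failure bounds.
arXiv:2609.12566, 2026.

\bibitem{DD} Y.~Dikstein and I.~Dinur. Agreement testing theorems on layered set
systems. In \emph{Proc. FOCS}, 2019.

\bibitem{DHKNT} I.~Dinur, P.~Harsha, T.~Kaufman, I.~Livni Navon and A.~Ta-Shma.
List decoding with double samplers. In \emph{Proc. SODA}, 2019.

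\bibitem{DK} I.~Dinur and T.~Kaufman. High dimensional expanders imply agreement
expanders. In \emph{Proc. FOCS}, 2017.

\bibitem{FLM} T.~Figiel, J.~Lindenstrauss and V.~D. Milman. The dimension of almost
spherical sections of convex bodies. \emph{Acta Math.} 139, 1977.

\bibitem{For} G.~D. Forney. \emph{Concatenated Codes}. MIT Press, 1966.

\bibitem{FP} J.~J.~F. Fournier and L.~Pigno. Analytic and arithmetic properties of
thin sets. \emph{Pacific J. Math.} 105, 1983.

\bibitem{GG} O.~Gabber and Z.~Galil. Explicit constructions of linear-sized
superconcentrators. \emph{J. Comput. System Sci.} 22, 1981.

\bibitem{GLR} V.~Guruswami, J.~R. Lee and A.~Razborov. Almost Euclidean subspaces
of $\ell_1^N$ via expander codes. \emph{Combinatorica} 30, 2010. arXiv:0709.0887.

\bibitem{HW} B.~Hemenway and M.~Wootters. Linear-time list recovery of high-rate
expander codes. \emph{Inform. and Comput.} 261, 2018.

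\bibitem{Ind} P.~Indyk. Uncertainty principles, extractors, and explicit embeddings
of $\ell_2$ into $\ell_1$. In \emph{Proc. STOC}, 2007.

\bibitem{JS} W.~B. Johnson and G.~Schechtman. Finite dimensional subspaces of $L_p$.
In \emph{Handbook of the Geometry of Banach Spaces}, Vol.~I, North-Holland, 2001.

\bibitem{Kas} B.~S. Kashin. Diameters of some finite-dimensional sets and classes
of smooth functions. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 41, 1977.

\bibitem{KO} T.~Kaufman and I.~Oppenheim. Construction of new local spectral high
dimensional expanders. In \emph{Proc. STOC}, 2018.

\bibitem{LW} I.~{\L}aba and H.~Wang. Decoupling and near-optimal restriction
estimates for Cantor sets. \emph{Int. Math. Res. Not.}, 2018.

\bibitem{LSV} A.~Lubotzky, B.~Samuels and U.~Vishne. Explicit constructions of
Ramanujan complexes of type $\tilde A_d$. \emph{European J. Combin.} 26, 2005.

\bibitem{Mey} Y.~Meyer. Endomorphismes des id\'eaux ferm\'es de $L^1(G)$, classes de
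Hardy et s\'eries de Fourier lacunaires. \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 1,
1968.

\bibitem{RT} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality
constraints using SDP hierarchies. In \emph{Proc. SODA}, 2012.

\bibitem{Rud} W.~Rudin. Trigonometric series with gaps. \emph{J. Math. Mech.} 9,
1960.

\bibitem{Sho} V.~Shoup. New algorithms for finding irreducible polynomials over
finite fields. \emph{Math. Comp.} 54, 1990.

\bibitem{SS} M.~Sipser and D.~A. Spielman. Expander codes. \emph{IEEE Trans. Inform.
Theory} 42, 1996.

\bibitem{Tal} M.~Talagrand. Sections of smooth convex bodies via majorizing
measures. \emph{Acta Math.} 175, 1995.

\bibitem{Tan} R.~M. Tanner. A recursive approach to low complexity codes.
\emph{IEEE Trans. Inform. Theory} 27, 1981.

\end{thebibliography}
\end{document}
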